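\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[top=35truemm,bottom=35truemm,left=30truemm,right=30truemm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sat}{\operatorname{Sat}}
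\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\tl}[1]{\widetilde{#1}}
\newcommand{\pair}[1]{\langle #1 \rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The wavefront upper bound for reductive groups]
{Base change and the wavefront upper bound conjecture for reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the upper bound conjecture of Ciubotaru--Kim and Hazeltine--Liu--Lo--Shahidi
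for the geometric wavefront sets of all irreducible representations
of all connected reductive $p$-adic groups with $p \gg 0$.
The nilpotent orbit on the dual side is read off from the Fargues--Scholze parameter,
so no unproven case of the local Langlands correspondence is assumed.
The proof applies unramified base change to a stable character built from formal degrees,
and detects the result in an Iwahori--Hecke algebra with equal parameters.
\end{abstract}

\maketitle

\section{Introduction}
The character of an irreducible representation $\pi$ of a reductive $p$-adic group
should be governed by the Langlands parameter of $\pi$.
One of the simplest predictions of this kind concerns size:
the monodromy of the parameter should bound the wavefront set of the Zelevinsky--Aubert dual of $\pi$.
Atobe and Ciubotaru \cite{AC} studied this prediction for split classical groups
by transferring characters to general linear groups.
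No such transfer is available for an exceptional group.
In this paper we prove the bound for every connected reductive group
and every irreducible representation, provided that $p$ is large.

Throughout, $F$ is a finite extension of $\Q_p$ with residue field $k$ of order $q$,
and $G$ is a connected reductive group over $F$ with complex dual group $G^\vee$.

\subsection{Wavefront sets}
Near the identity, the character of an irreducible representation $\pi$ of $G(F)$
is a linear combination of Fourier transforms of nilpotent orbital integrals.
Let $\bar\NN(\pi)$ be the set of geometric nilpotent orbits
containing a rational orbit with nonzero coefficient.
Its maximal elements for the closure order form the \emph{geometric wavefront set} of $\pi$.
We write $\hat\pi$ for the Zelevinsky--Aubert dual of $\pi$.
A representation is \emph{anti-tempered} if its dual is tempered.

We denote by $d = d_G$ the Spaltenstein duality between nilpotent orbits of $G$ and of $G^\vee$,
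in either direction.
We write $\Ind$ for Lusztig--Spaltenstein induction,
and $\Sat$ for the orbit in a larger group generated by an orbit in a subgroup.
The map $d$ reverses the order, and for a Levi subgroup $L$ we have
\begin{equation}\label{BV}
\oo \leq d(\oo^\vee) \iff \oo^\vee \leq d(\oo),
\qquad
d_G(\Sat \oo_L^\vee) = \Ind d_L(\oo_L^\vee).
\end{equation}
See \cite[Appendix A]{BV}.

\subsection{The monodromy orbit}
Fix an isomorphism $\overline{\Q}_\ell \cong \C$.
Fargues and Scholze \cite{FS} attach to $\pi$ a semisimple parameter $W_F \to {}^LG$.
The hyperbolic part of its value at a Frobenius element is conjugate to $q^{\nu(\pi)}$,
where $\nu(\pi)$ is a real cocharacter of a maximal torus of $G^\vee$, taken modulo the Weyl group.
We call $\nu(\pi)$ the \emph{real infinitesimal character} of $\pi$.
It is compatible with normalized parabolic induction, with central characters,
and with homomorphisms inducing an isomorphism of adjoint groups \cite[Theorem I.9.6]{FS}.

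Let $\delta$ be a discrete series representation, always with unitary central character.
Suppose that $2\nu(\delta)$ is the neutral element of an $\mathfrak{sl}_2$-triple.
Then it determines a nilpotent orbit, which we denote by $\oo^\vee(\delta)$.
If $\phi \colon W_F \times \SL_2(\C) \to {}^LG$ is a tempered $L$-parameter
whose semisimplification is the Fargues--Scholze parameter of $\delta$,
then $\oo^\vee(\delta)$ is the orbit defined by $\phi|_{\SL_2(\C)}$.

For a general $\pi$, the tempered representation in the Langlands data of $\pi$
occurs in a representation induced from a discrete series representation $\delta$ of a Levi subgroup $L$.
The pair $(L,\delta)$ is unique up to conjugacy, and we put
\[
\oo^\vee(\pi) = \Sat \oo^\vee(\delta).
\]

\subsection{The conjecture and the main result}
The following conjecture is due to Ciubotaru--Kim \cite{CK} and Hazeltine--Liu--Lo--Shahidi \cite{HLLS}.
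Its formulation presupposes a local Langlands correspondence $\pi \mapsto \phi_\pi$.

\begin{conj}[The upper bound conjecture]\label{upper}
Let $\oo^\vee_{\phi_\pi}$ be the nilpotent orbit defined by $\phi_\pi|_{\SL_2(\C)}$.
Then $\oo \leq d(\oo^\vee_{\phi_\pi})$ for every $\oo \in \bar\NN(\hat\pi)$.
\end{conj}

Earlier results include the following.
\begin{itemize}
\item
The conjecture holds for $\GL_n$ and its inner forms \cite{MW, HLLS},
and for $G_2$ and certain depth-zero supercuspidal representations of classical groups \cite{CK}.
\item
It holds for unipotent representations with real infinitesimal character of inner forms of split groups \cite{CMBO}.
\item
For split classical groups with $p \gg 0$, Atobe and Ciubotaru \cite{AC} proved the bound on the dimension of $\oo$.
They obtained the full statement under a hypothesis on twisted transfer.
An unconditional proof for classical groups, by Liu, Lo, Shahidi and Zhang, is announced in \cite{HLLS}.
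\item
Lo \cite{Lo} treated the case where $\hat\pi$ is generic, under assumptions on the correspondence.
\item
For real groups, the analogous bound for Arthur packets is proved in \cite{AIMV}.
\end{itemize}

Our main result has no restriction on the type of $G$, on its inner form, or on the depth of $\pi$.

\begin{thm}\label{main}
There is a constant $p_0$, depending only on the absolute root datum of $G$
and on the ramification index of $F/\Q_p$, such that the following hold for $p > p_0$.
\begin{enumerate}
\item
For every discrete series representation $\delta$ of a Levi subgroup $L$ of $G$,
the element $2\nu(\delta)$ is the neutral element of an $\mathfrak{sl}_2$-triple for $L^\vee$.
Hence $\oo^\vee(\pi)$ is defined for all $\pi$.
\item
For every irreducible representation $\pi$ of $G(F)$ and every $\oo \in \bar\NN(\hat\pi)$, we have
\[
\oo \leq d(\oo^\vee(\pi)).
\]
\end{enumerate}
\end{thm}

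\begin{cor}\label{cor}
Let $p > p_0$.
Consider any local Langlands correspondence for $G$ and its Levi subgroups
which is compatible with tempered induction and with the Langlands classification.
Suppose that it sends discrete series representations to tempered parameters
lifting their Fargues--Scholze parameters.
Then Conjecture \ref{upper} holds for this correspondence.
\end{cor}

Indeed, for such a correspondence $\oo^\vee_{\phi_\pi} = \oo^\vee(\pi)$.
For tempered $\pi$, Theorem \ref{main} is the inequality in the local form of Jiang's conjecture \cite{J}
for anti-tempered Arthur packets.
By \cite{HLLS}, the inequality for other Arthur packets follows from Conjecture \ref{upper}
wherever these packets are defined and satisfy the closure ordering relation.

\begin{rem}
It is also conjectured that, for quasi-split $G$, the bound is attained in each anti-tempered packet.
We do not prove this, and we say nothing about small $p$.
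\end{rem}

\subsection{Outline of the proof}
Let $\delta$ be a discrete series representation.
In Section \ref{sec.types} we bound $\bar\NN(\hat\delta)$ in terms of Lusztig's families
for the finite reductive groups that occur in Yu's construction.
This follows the method of Barbasch--Moy \cite{BM} and Okada \cite{Ok},
combined with the expansion of Kim--Murnaghan \cite{KM}, which was applied to wavefront sets in \cite{CK}.

The difficulty is to relate these families to $\nu(\delta)$,
since neither the parameter of $\delta$ nor its packet is known explicitly.
We do this in Section \ref{sec.BC}.
As in \cite{Kon, V, AC}, we use a twisted character identity,
but ours is the one for unramified base change, which exists for every group.
By a theorem of Hansen \cite{Han}, $\hat\delta$ occurs in a stable virtual character
with real infinitesimal character $\nu(\delta)$, and we can control the signs of its coefficients.
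After base change, Shintani descent turns a family occurring in $\hat\delta$, even a cuspidal one,
into a nonzero twisted trace on a \emph{principal series} Hecke module.
Such traces are determined by their weights.
The weights come from non-singular supercuspidal representations of Levi subgroups,
whose parameters are known by the work of Cotner--Feng \cite{CF}.

We then have two nilpotent orbits, one in a centralizer in $G$ and one in a centralizer in $G^\vee$.
Section \ref{sec.duality} compares them.
The inequality proved there (Proposition \ref{SI}) plays the role of \cite[Proposition 3.1]{AC}.
It has to allow outer automorphisms, because Yu's twisted Levi subgroups can be ramified even when $G$ is split.

\section{Types and wavefront sets}\label{sec.types}

\subsection{Yu's construction}
We choose $p_0$ so that the following standard conditions hold for $G$ and its twisted Levi subgroups.
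The group splits over a tame extension,
and $p$ is odd, good, and prime to the orders of the Weyl group and of $\pi_1(G_{\mathrm{der}})$.
The exponential is a bijection $\g_{0+} \to G_{0+}$ compatible with the subgroups used below.
There is an invariant form $\pair{\,,\,}$ on $\g$ for which $\g_{y,r}$ and $\g_{y,(-r)+}$ are dual lattices,
with respect to an additive character $\psi$ of conductor the maximal ideal.
Finally, the hypotheses of \cite{KM, DB, L3} hold.
These conditions persist over unramified extensions of $F$.

A \emph{wild datum} is a tame twisted Levi sequence $G^0 \subset \dots \subset G^N = G$
together with an element $\Gamma = \Gamma_0 + \dots + \Gamma_N$ of $\g(F)$.
Here $\Gamma_i$ is central in $\g^i$,
and for $i < N$ it is $G^{i+1}$-generic of depth $-2s_i$, with $0 < s_0 < \dots < s_{N-1}$.
Thus $G^0$ is the centralizer of $\Gamma$.
For $y$ in the building of $G^0$, put
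\[
K_y = G^0_{y,0}\, G^1_{y,s_0} \cdots G^N_{y,s_{N-1}}, \qquad
K_y^{++} = G^0_{y,0+}\, G^1_{y,s_0+} \cdots G^N_{y,s_{N-1}+}.
\]
Let $K_y^+$ be the pro-$p$ radical of $K_y$.
Then $K_y/K_y^+ = \sG_y(k)$, where $\sG_y$ is the connected reductive quotient of $G^0$ at $y$.

Yu \cite{Yu} constructs a representation of $K_y$ from Weil--Heisenberg representations
and from characters attached to the $\Gamma_i$.
We take these characters to be trivial on elements of finite order prime to $p$.
Let $\kappa_y$ be this representation twisted by the sign character $\epsilon_y$ of \cite{FKS}.
Its restriction to $K_y^+$ is the unique irreducible representation
on which $K_y^{++}$ acts by $\psi_\Gamma(\exp Y) = \psi(\pair{\Gamma,Y})$.
For an admissible representation $\pi$, the space
\[
V_y(\pi) = \Hom_{K_y^+}(\kappa_y, \pi)
\]
is a representation of $\sG_y(k)$, and the $\psi_\Gamma$-isotypic part of $\pi$ is $\kappa_y \otimes V_y(\pi)$.
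We write $\rk$ for the split rank, and use three facts.
\begin{description}
\item[(Y1)]
If $z$ is close to $y$, then $\sG_z$ is a Levi subgroup of $\sG_y$,
and $V_z(\pi)$ is the Harish-Chandra restriction of $V_y(\pi)$.
\item[(Y2)]
Every irreducible $\pi$ has $V_y(\pi) \neq 0$ for some $\Gamma$ and $y$ \cite{Fi}.
Let $\rho$ be a constituent of $V_y(\pi)$ with cuspidal support on $\sL \subset \sG_y$.
Then $\pi$ has cuspidal support on a Levi subgroup $M$ with $\rk Z(M) = \rk Z(\sL)$ \cite{KY}.
If $M = G$, then $\pi$ is given by the twisted Yu construction applied to a representation lying over $\rho$.
\item[(Y3)]
Let $E/F$ be unramified with Frobenius $\sigma$.
The representation $\kappa_y$ of $K_y(E)$ has an extension $\tl\kappa_y$ to $K_y(E) \rtimes \pair{\sigma}$
whose twisted character is the Shintani lift of the character of $\kappa_y$ on $K_y(F)$.
\end{description}

We recall the source of (Y1) and (Y3).
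Consider the parahoric subgroup of a maximally unramified maximal torus of $G^0$.
By the formula of \cite[\S4.1]{FKS}, the restriction of $\epsilon_y$ to it
is the quadratic character defined by a sum of roots.
These roots are selected by conditions which involve only $y$ and the action of inertia.
So $\epsilon_y$ is compatible with unramified base change,
and (Y3) follows from the Shintani lifting of Weil--Heisenberg representations \cite{HW}.
The same formula shows that $\epsilon_y/\epsilon_z$ cancels the determinant character
in G\'erardin's restriction formula \cite[Theorem 2.4]{Ge}.
This gives (Y1); see \cite{AFMO2}.

\subsection{Families}\label{sec.families}
Let $\rho$ be an irreducible representation of $\sG_y(k)$,
and let $(\sT,\theta)$ be a Deligne--Lusztig pair defining its rational series.
Lift $\sT$ to a maximally unramified maximal $F$-torus $T \subset G^0$.
Its apartment $\mathcal{A}$ over the maximal unramified extension contains $y$.
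It is an affine space under $V = X_*(T)^{I} \otimes \R$, where $I$ is the inertia group,
and it carries an action of Frobenius $\sigma$.

View $\theta$ as a character of $X_*(\sT) = X_*(T)^I$ of finite order.
Let $W_\theta$ be the group generated by the reflections in the affine roots $a$ of $G^0$ with $\theta(a^\vee) = 1$.
Let $W_0 = W_{\theta,y}$ be the stabilizer of $y$ in $W_\theta$.
We choose $(\sT,\theta)$ so that $\sigma$ preserves a positive system for $W_0$.
Then $\sigma$ preserves an alcove $C$ of $W_\theta$ whose closure contains $y$.

These groups have a complex description.
Let $\GG \supset \TT$ be the complex group with the root datum of $(G^0,T)$, and let $W$ be its Weyl group.
Let $\tau$ be the pinned automorphism given by a generator of tame inertia.
The point $y$ gives an element $x \in \TT\tau$
whose connected centralizer $\GG_x$ has the root system of $\sG_y$.
The character $\theta$ gives an element $s \in \TT^\vee\tau$.
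We denote its connected centralizer by
\[
H^\vee \subset \GG^\vee \subset G^\vee.
\]
The Weyl groups $W_x$ of $\GG_x$ and $W_H$ of $H^\vee$ are subgroups of $W^\tau$.

Consider a reflection in $W^\tau$, and the roots of $\GG$ whose restrictions lie on its line.
There are two possibilities.
\begin{itemize}
\item
The positive ones form a $\tau$-orbit of $n$ orthogonal roots $\alpha$.
Then the walls are $\alpha \in \frac{1}{n}\Z$, and all have coroot $\beta = \sum \alpha^\vee$.
They are walls of $W_\theta$ exactly when $\theta(\beta) = 1$.
The shortest translation is then $\beta/n$, which is a root of $H^\vee$.
\item
They form copies of $A_2$, as for a ramified $\SU_3$.
A root of $\GG_x$ or of $H^\vee$ on this line is the restriction of a simple root of $A_2$, or twice it.
In the latter case we call it \emph{doubled}.
The walls alternate between coroots $\beta$ and $2\beta$,
and the root of $\GG_x$ is doubled on those with coroot $\beta$.
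If $\theta(\beta) = 1$, all of them are walls of $W_\theta$, and the root of $H^\vee$ is not doubled.
If $\theta(\beta) = -1$, every second one is, and the root of $H^\vee$ is doubled.
\end{itemize}
It follows that $W_\theta = Q \rtimes W_H$, where $Q \subset V$ is the root lattice of $H^\vee$, and that
\begin{equation}\label{W0}
\parbox{0.85\textwidth}{
$W_0$ is generated by the reflections lying in $W_x \cap W_H$,
omitting those for which the roots of $\GG_x$ and of $H^\vee$ are both doubled.}
\end{equation}
This description is symmetric in $(\GG,x)$ and $(\GG^\vee,s)$.

Lusztig \cite{L1} attaches to $\rho$ a $\sigma$-stable family $\FF$ of representations of $W_0$.
We normalize it so that semisimple characters have $\FF = \{\mathbf{1}\}$.
Let $\chi_\FF$ be the special member of $\FF$.
We normalize the Springer correspondence so that the trivial representation corresponds to the regular orbit.
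Truncated induction of $\chi_\FF$ to $W_x$ and to $W_H$ gives the Springer representations of nilpotent orbits
\[
\oo_x(\FF) \text{ for } \GG_x, \qquad \oo_H(\FF) \text{ for } H^\vee.
\]
By \cite[Theorem 11.2]{L3} and \cite{AA},
if $\rho$ occurs in the generalized Gelfand--Graev representation of a nilpotent element,
then that element lies in the closure of $\oo_x(\FF \otimes \sgn)$.
Here, as usual, a disconnected center is handled by a regular embedding.

For a $\sigma$-stable representation $\chi$ of $W_0$ with an extension $\tl\chi$ to $W_0 \rtimes \pair{\sigma}$, put
\[
R_{\tl\chi} = \frac{1}{|W_0|} \sum_{w \in W_0} \tl\chi(w\sigma)\, R_{\sT_w}^{\theta}.
\]
Let $a_\FF$ be the least degree in which $\chi_\FF$ occurs in $\Sym(V)$.
It occurs there once, and no other member of $\FF$ occurs in degree at most $a_\FF$.
This occurrence defines an extension $\tl\chi_\FF$, and we write $R_\FF = R_{\tl\chi_\FF}$.

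\begin{lem}\label{sign}
Let $\rho'$ be an irreducible representation of $\sG_y(k)$ with cuspidal support on $\sL$.
Then $\pair{\rho',R_\FF} \neq 0$ if and only if $\rho'$ lies in the series of $(\sT,\theta)$ and has family $\FF$.
In this case its sign is $(-1)^{\rk G^0 + \rk Z(\sL)}$.
\end{lem}
\begin{proof}
The first statement is part of Lusztig's multiplicity formula \cite[Theorem 4.23]{L1}.
Let $\rho''$ be the irreducible Alvis--Curtis dual of $\rho'$. Then
\[
\pair{\rho', R_{\sT_w}^\theta} = (-1)^{\rk \sT_w + \rk Z(\sL)} \pair{\rho'', R_{\sT_w}^\theta}.
\]
The degree polynomial of $\rho''$ is positive for large values of its variable $t$.
Up to a factor which is also positive for large $t$, it equals
\[
\sum_{w \in W_0} \frac{(-1)^{\rk \sG_y + \rk \sT_w} \pair{\rho'', R_{\sT_w}^\theta}}{\det(t - w\sigma \mid V)}
= (-1)^{\rk \sG_y + \rk Z(\sL)} \sum_{w \in W_0} \frac{\pair{\rho', R_{\sT_w}^\theta}}{\det(t - w\sigma \mid V)}.
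\]
Expand the last sum in powers of $t^{-1}$.
Its leading term is $|W_0| \pair{\rho',R_\FF}\, t^{-\dim V - a_\FF}$.
Since $\rk \sG_y = \rk G^0$, the lemma follows.
\end{proof}

\subsection{A bound in terms of families}

\begin{prop}\label{WF}
Let $\pi$ be irreducible, let $\Gamma$ be a wild datum for which some $V_y(\pi)$ is nonzero,
and let $\oo \in \bar\NN(\pi)$.
Then there are a point $y$ and a constituent $\rho$ of $V_y(\pi)$, with family $\FF$, such that
\[
\oo \leq \Ind_{G^0}^G \bigl( \Sat \oo_x(\FF \otimes \sgn) \bigr).
\]
\end{prop}
\begin{proof}
Kim and Murnaghan \cite{KM} show that on $\g_{0+}$ we have
\[
\Theta_\pi \circ \exp = \sum_n c_n\, \hat\mu_{\Gamma+n},
\]
where $n$ runs over the nilpotent $G^0(F)$-orbits in $\g^0(F)$.
The nilpotent orbits in the germ of $\hat\mu_{\Gamma+n}$
lie in the closure of the cone over the orbit of $\Gamma+n$.
Hence they lie in the closure of the orbit induced from $n$.
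So it is enough to bound $n$ when it is maximal, for the $p$-adic closure order, among those with $c_n \neq 0$.

By \cite{DB}, there is a point $y$ such that $n$ belongs to an $\mathfrak{sl}_2$-triple in $\g^0_{y,0}$
lifting a triple in the Lie algebra of $\sG_y$.
Move $y$ slightly along the cocharacter of this triple, to a point $z$ where $n$ has depth $-r$, with $r > 0$ small.
Every nilpotent orbit meeting $n + \g^0_{z,(-r)+}$ has $n$ in its closure \cite{BM, DB}.
Put
\[
U = G^0_{z,r}\, G^1_{z,s_0+} \cdots G^N_{z,s_{N-1}+} = \exp \uu.
\]
Then $\psi_{\Gamma+n}$ is a character of $U$.
Its multiplicity in $\pi$ is a positive multiple of
\begin{equation}\label{mult}
\sum_{n'} c_{n'}\, \mu_{\Gamma+n'}(\Gamma + n + \uu^\perp).
\end{equation}
Here $\uu^\perp$ is the sum of $\g^0_{z,(-r)+}$ and the lattices $\mathfrak{m}^i_{z,-s_i}$,
where $\mathfrak{m}^i$ is the orthogonal complement of $\g^i$ in $\g^{i+1}$.

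The map $\operatorname{ad}\Gamma$ sends $\mathfrak{m}^i_{z,s_i}$ isomorphically onto $\mathfrak{m}^i_{z,-s_i}$.
By successive approximation we can therefore remove the $\mathfrak{m}^i$-component
of an element of $\Gamma + n + \uu^\perp$, for $i = N-1, \dots, 0$ in turn.
The errors introduced in $\g^i$ have depth at least $0$.
So every such element is conjugate to some $\Gamma + Y$ with $Y \in n + \g^0_{z,(-r)+}$.
If $\Gamma + Y$ is conjugate to $\Gamma + n'$, the genericity of the $\Gamma_i$
forces the conjugating element to lie in $G^0(F)$.
Then $n$ is in the closure of the orbit of $n'$.
Hence only the term $n' = n$ survives in \eqref{mult}, and $\psi_{\Gamma+n}$ occurs in $\pi$.

The group $U$ contains $K_y^{++}$, on which $\psi_{\Gamma+n} = \psi_\Gamma$.
So $\psi_{\Gamma+n}$ occurs in $\kappa_y \otimes V_y(\pi)$.
The $\psi_\Gamma$-isotypic part of $\kappa_y$ under $U \cap K_y^+$
consists of the vectors fixed by the positive weight part of the Heisenberg groups.
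All of $U$ acts on this part by $\psi_\Gamma$.
Hence $V_y(\pi)$ contains the character defined by the reduction $\bar{n}$ of $n$
on the image of $G^0_{z,r}$ in $\sG_y(k)$, which is the subgroup of weights at least $2$.
This character induces a multiple of the generalized Gelfand--Graev representation of $\bar{n}$.
So $\bar{n} \leq \oo_x(\FF \otimes \sgn)$ for the family $\FF$ of some constituent of $V_y(\pi)$.
Finally, $n$ and $\bar{n}$ have the same cocharacter,
so the geometric orbit of $n$ is the saturation of the orbit of $\bar{n}$.
\end{proof}

\section{Unramified base change}\label{sec.BC}
In this section the center of $G$ is connected.
Thus $G$ and its Levi subgroups are extended pure inner forms of quasi-split groups.
Let $G^*$ be the quasi-split inner form of $G$.
Virtual characters are finite complex linear combinations of irreducible characters.
We write $D$ for the Aubert involution on them.
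If $\pi$ has cuspidal support on $M$, then $D(\pi) = \pm(-1)^{\rk Z(M)}\hat\pi$,
where the sign $\pm$ depends only on the group \cite{Au}.

\subsection{Stable characters}
We use the following results.
\begin{description}
\item[(S1)]
A stable virtual character $\Xi^*$ of $G^*(F)$ transfers to a stable virtual character $\Xi$ of $G(F)$
with the same values at matching elements.
The space $\EE$ of elliptic tempered virtual characters of $G(F)$ with a given unitary central character
is an orthogonal sum $\EE^{\st} \oplus \EE^{\mathrm{unst}}$.
The elements of $\EE^{\st}$ are the transfers of stable elliptic tempered virtual characters.
The pseudo-coefficients of elements of $\EE^{\mathrm{unst}}$ have zero stable orbital integrals.
Stable tempered characters separate stable orbital integrals \cite{Ar}.
\item[(S2)]
The involution $D$ and the Jacquet functors preserve stability,
and $D$ commutes with the above transfer up to sign \cite{Hi}.
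\item[(S3)]
The components of a stable virtual character under the decomposition by Fargues--Scholze parameters are stable.
Transfer to $G$ respects this decomposition \cite[Theorems 1.1, 1.4]{Han}.
\item[(S4)]
A non-singular supercuspidal representation has an irreducible Fargues--Scholze parameter
\cite[Theorem 1.1.1]{CF}.
Hence its real infinitesimal character is its central exponent.
\end{description}

The next lemma is a finite version of the stability of the sum of a packet weighted by formal degrees.

\begin{lem}\label{positive}
Let $\delta$ be a discrete series representation, let $\nu = \nu(\delta)$, and let $r \geq 0$.
There is a stable elliptic tempered virtual character $\Theta$,
all of whose constituents have real infinitesimal character $\nu$,
whose part of depth at most $r$ is
\[
\sum_{\delta'} \deg(\delta')\, \Theta_{\delta'}.
\]
Here $\delta'$ runs over the discrete series representations of depth at most $r$
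with $\nu(\delta') = \nu$ and with the same central character as $\delta$,
and $\deg$ is the formal degree.
\end{lem}
\begin{proof}
The space $\EE$ is the orthogonal sum of its parts $\EE_\nu$ with given real infinitesimal character.
By (S3), $\EE^{\st}$ is compatible with this sum, and hence so is $\EE^{\mathrm{unst}}$.
Let $\EE_{\nu,r} \subset \EE_\nu$ be the finite-dimensional part of depth at most $r$.
The orthogonal projection of $\EE^{\st} \cap \EE_\nu$ to $\EE_{\nu,r}$
is the orthogonal complement of $\EE^{\mathrm{unst}} \cap \EE_{\nu,r}$.
By the Plancherel formula, the inner product of an element of $\EE_{\nu,r}$ with the displayed sum
is the value at $1$ of its pseudo-coefficient.
Evaluation at $1$ is a stable distribution \cite{Ko2}, so this value vanishes on $\EE^{\mathrm{unst}}$.
\end{proof}

\subsection{Twisted transfer}
Let $E/F$ be unramified of degree $m$, with residue field $k_E$ of order $q_E$.
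Let $\tl{G}$ be the coset of Frobenius in $G^*(E) \rtimes \mathrm{Gal}(E/F)$.
For strongly regular $g \in \tl{G}$, the element $g^m$ determines a stable conjugacy class $Ng$ in $G^*(F)$.

A \emph{twisted character} is the character on $\tl{G}$ of an irreducible Frobenius-stable representation of $G^*(E)$.
It is determined by that representation up to a scalar.
The \emph{constituents} of a virtual twisted character are the representations occurring with nonzero coefficient.
For the principal endoscopic datum of $\tl{G}$, whose transfer factor is $1$,
the spectral transfer theorem of \cite[Chapter XI]{MW2} says the following.
\begin{description}
\item[(T)]
For every stable virtual character $\Xi^*$ of $G^*(F)$,
there is a virtual twisted character $\tl\Xi$ with $\tl\Xi(g) = \Xi^*(Ng)$ for all strongly regular $g \in \tl{G}$.
\end{description}
The theorem is stated there for elliptic characters, and the general case follows by parabolic induction.
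By Casselman's character formula and its twisted form \cite{Ro},
the map $\Xi^* \mapsto \tl\Xi$ commutes with the normalized Jacquet functors $r_P$
for $F$-parabolic subgroups $P$ of $G^*$.
It also preserves central exponents.

\begin{lem}\label{langlands}
If the constituents of $\Xi^*$ are anti-tempered, then so are those of $\tl\Xi$.
\end{lem}
\begin{proof}
Suppose not, and choose a constituent $\Pi$ for which the Langlands exponent of $\hat\Pi$ has maximal norm.
By uniqueness, the Langlands data of $\hat\Pi$ are Frobenius-stable,
so their parabolic subgroup may be taken to be defined over $F$.
The inducing representation occurs exactly once in the appropriate Jacquet module of $\hat\Pi$.
By maximality, it does not occur in that of $\hat\Pi'$ for any other constituent $\Pi'$.
Jacquet functors commute with duality up to passing to the opposite parabolic \cite{Au}.
So a Jacquet module of $\tl\Xi$ has a central exponent which an anti-tempered representation cannot have.
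The same is then true of $\Xi^*$, a contradiction.
\end{proof}

An element $\sigma \in \tl{G}$ with $\sigma^m$ central defines an inner form of $G^*$
which becomes isomorphic to $G^*$ over $E$.
For $m$ sufficiently divisible, $G$ arises in this way.
We fix such a $\sigma$, identify $G(E)$ with $G^*(E)$, and regard $\sigma$ as the Frobenius of $G$.
Let $\Gamma$ be a wild datum for $G$.
By (Y3), for a point $y$ of the building of $G^0$ over $F$,
we get a virtual twisted character $V_y(\tl\Xi)$ of $\sG_y(k_E)\sigma$.
Let $\Sh$ denote Shintani descent.

\begin{lem}\label{descent}
If the central element $\sigma^m$ acts on $\Xi^*$ by a scalar $\zeta$,
then $\Sh V_y(\tl\Xi) = \zeta\, V_y(\Xi)$.
\end{lem}
\begin{proof}
We argue as in \cite{Ko1}.
The group $K_y$ comes from a connected pro-algebraic group over $k$.
Lang's theorem gives a bijection $\mathrm{Nm}$ from the twisted conjugacy classes of $K_y(E)$
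to the conjugacy classes of $K_y(F)$.
It is compatible with passage to finite quotients, and preserves the invariant probability measures.
Moreover $N(g\sigma)$ matches $\sigma^m\, \mathrm{Nm}(g)$.
For a class function $f$ on $\sG_y(k)$, (T) and (Y3) therefore give
\[
\int_{K_y(E)} \tl\Xi(g\sigma)\, \overline{\tr\tl\kappa_y(g\sigma)\, f(\mathrm{Nm}\, g)}\, dg
= \zeta \int_{K_y(F)} \Xi(g)\, \overline{\tr\kappa_y(g)\, f(g)}\, dg.
\]
The left side is $\pair{\Sh V_y(\tl\Xi), f}$, and the right side is $\zeta \pair{V_y(\Xi), f}$.
\end{proof}

\subsection{The Hecke module}\label{sec.hecke}
Fix $(T,\theta,C)$ as in Section \ref{sec.families}.
We take $m$ sufficiently divisible in terms of these data.
In particular the Galois group of $E$ acts trivially on $V$.
Let $\theta_E$ be the composite of $\theta$ with the norm.

For a point $z \in C$ in general position we have $\sG_z = \sT$.
For an admissible representation $\Pi$ of $G(E)$, let $\MM(\Pi)$ be the $\theta_E$-isotypic part of $V_z(\Pi)$.
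The pair $(K_z, \kappa_z \otimes \theta_E)$ is a Kim--Yu type.
It is a cover of a type for the centralizer $L$ of the maximal $E$-split subtorus of $T$.

By \cite{AFMO2}, its Hecke algebra is isomorphic to that of the depth-zero type $(G^0_{z,0}, \theta_E)$,
compatibly with supports and involutions.
By \cite{Mo, AFMO1}, the latter is the crossed product of a twisted group algebra
with the Iwahori--Hecke algebra $\HH$ of $W_\theta$.
All parameters of $\HH$ equal $q_E$, since the reductive quotients are split over $k_E$.
Each double coset supports at most a line of functions.
The normalized intertwining operators of \cite{AFMO1} identify the $\HH$-modules $\MM(\Pi)$
for different $z \in C$, and they compose transitively when no wall of $W_\theta$ is crossed twice.
We record what this gives.
\begin{description}
\item[(H1)]
Since $\sigma$ preserves $C$, an extension of $\Pi$ to $\tl{G}$ gives an invertible operator $A$ on $\MM(\Pi)$
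with $A T_w A^{-1} = T_{\sigma(w)}$.
The operator $T_wA$ comes from a function supported on $K_z w\sigma K_z$.
\item[(H2)]
Let $y \in \overline{C}$ and take $z$ close to $y$.
By (Y1), $\MM(\Pi)$ is the $\theta_E$-isotypic part of the Harish-Chandra restriction of $V_y(\Pi)$ to $\sT$.
The subalgebra $\HH(W_{\theta,y})$ acts on it by the Howlett--Lehrer operators,
because the generators have the same supports and quadratic relations.
\item[(H3)]
Fix a special vertex of $C$, and hence a positive chamber $V^+ \subset V$ for $H^\vee$.
For a translation $\lambda \in V^+$ coming from $T(E)$,
let $b_\lambda$ be an element of norm one supported on its double coset.
These elements multiply up to scalars of absolute value $1$,
and for $\lambda \in Q$ we take them to be the Bernstein elements of $\HH$.
Let $P$ be a parabolic subgroup with Levi subgroup $L$ whose chamber lies in $V^+$.
The theory of covers \cite[\S7]{BK} identifies $\MM(\Pi)$ with the corresponding space for $r_P\Pi$,
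and $b_\lambda$ acts as $\lambda$ up to a scalar of absolute value $1$.
\end{description}

By (H3), the absolute values of the weights of $\MM(\Pi)$ have the form $q_E^{\mu}$, with $\mu \in V^*$,
and each such $\mu$ is an exponent of $r_P\Pi$ for all these $P$ at once.
We call the $\mu$ the \emph{real weights}.
If $\Pi$ is anti-tempered, they satisfy the reversed Casselman inequality on the whole of $V^+$.
Hence
\begin{equation}\label{anti}
\parbox{0.85\textwidth}{
if $\Pi$ is anti-tempered, then $\MM(\Pi)$ is an anti-tempered $\HH$-module,
and its real weights vanish on $V^{W_H}$.}
\end{equation}

Applying $\MM$ to $\tl\Xi$ gives a virtual twisted $\HH$-module $\MM(\tl\Xi)$.
Let $y \in \overline{C}$ be fixed by $\sigma$, and let $\tl\chi$ be as in Section \ref{sec.families}.
We write $[\MM : \tl\chi]$ for the trace of $A$ on $\Hom_{\HH(W_{\theta,y})}(\tl\chi, \MM)$,
identifying representations of finite Hecke algebras and of Weyl groups by Tits deformation.

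\begin{lem}\label{shintani}
There is a constant $c \neq 0$, independent of $\Xi^*$, $y$ and $\tl\chi$,
such that in the situation of Lemma \ref{descent}
\[
\zeta \pair{V_y(\Xi), R_{\tl\chi}} = c\, [\MM(\tl\Xi) : \tl\chi].
\]
\end{lem}
\begin{proof}
For $m$ sufficiently divisible, the uniform almost characters are the Shintani descents
of the principal series characters of $\sG_y(k_E)$.
See \cite[Chapter 2]{L1}, \cite[Chapter III]{DM} and \cite[\S2]{Sh}.
Precisely, there is a constant $c_y \neq 0$ such that
\[
\pair{\Sh \mathsf{V}, R_{\tl\chi}} = c_y\, [\MM : \tl\chi]
\]
for every $\tl\chi$ and every twisted representation $\mathsf{V}$ of $\sG_y(k_E)\sigma$,
where $\MM$ is the Howlett--Lehrer module of $\mathsf{V}$ for $\theta_E$.
The case of a disconnected center reduces to the connected one by inducing $\mathsf{V}$ along a regular embedding,
which does not change $\MM$.
With Lemma \ref{descent} and (H2), this gives the formula with $c_y$ in place of $c$.

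Multiply by $\tl\chi(\sigma)$ and sum over $\chi$. We get
\[
\zeta \pair{V_y(\Xi), R_\sT^\theta} = c_y \tr(A \mid \MM(\tl\Xi)).
\]
By (Y1), the left side is locally constant in $y$ on the connected set $\mathcal{A}^\sigma$, hence constant.
It is nonzero for some $\Xi^*$.
Indeed, the function $\tr\kappa_y \cdot R_\sT^\theta$ on $K_y$ does not vanish at $1$,
so its stable orbital integrals are not all zero, and (S1) applies.
Therefore $c_y$ is independent of $y$.
\end{proof}

\subsection{Linear independence of twisted weights}
Let $\Lambda \supset Q$ be the weight lattice of the root system of $H^\vee$.
Let $\HH^e = \HH \rtimes \Omega$, with $\Omega \cong \Lambda/Q$,
be the Hecke algebra of $\Lambda \rtimes W_H$.
As an automorphism of the affine Dynkin diagram, $\sigma = \omega_0\sigma_0$,
where $\omega_0 \in \Omega$ and $\sigma_0$ fixes the chosen special vertex.
A twisted $\HH^e$-module is a pair $(\MM,A)$ as in (H1).
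The operator $A_0 = T_{\omega_0}^{-1}A$ satisfies $A_0 b_\lambda A_0^{-1} = b_{\sigma_0\lambda}$.
Hence
\[
\tr(b_\lambda A_0 \mid \MM) = \sum_t c_t\, t(\lambda) \qquad (\lambda \in \Lambda),
\]
where $t$ runs over the $\sigma_0$-fixed characters of $\Lambda$.
Put $\wt(\MM) = \sum_t c_t [t]$.
The untwisted graded case of the next lemma is due to Evens and Mirkovi\'c \cite{EM}.

\begin{lem}\label{EM}
If $\MM$ is a virtual twisted $\HH^e$-module with nonzero twisted character, then $\wt(\MM) \neq 0$.
\end{lem}
\begin{proof}
For a $\sigma_0$-stable set $J$ of simple roots,
let $\HH_J$ be the subalgebra generated by all $b_\lambda$ and the finite Hecke algebra of $W_J$.
We prove the statement for $\HH_J$ by induction on $J$.
Suppose that $\wt(\MM) = 0$ but $\MM \neq 0$.
We may assume that $\MM$ has a central character.
By induction, its restriction to every smaller $\sigma_0$-stable $\HH_{J'}$ is zero.

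Choose a constituent whose Langlands exponent has maximal norm.
If it is not tempered modulo the center,
then, as in Lemma \ref{langlands}, its inducing module survives in one of these restrictions.
So all constituents are tempered modulo the center.
Applying the Iwahori--Matsumoto involution, we see that they are also anti-tempered modulo the center.
Hence the central character is $W_Jt$ with $|t(\alpha)| = 1$ for all $\alpha \in J$.

The dual group of $\HH_J$ has a simply connected derived group.
So the only simple module with this central character is the principal series module $I(t)$ \cite{KL}.
The quotient of $\Hom(\Lambda,\C^\times)$ by $W_J$ is a product of affine lines and copies of $\C^\times$.
Its coordinates are indexed by the fundamental weights, and $\sigma_0$ permutes them.
Its fixed locus is therefore irreducible, and has the same dimension as $\Hom(\Lambda,\C^\times)^{\sigma_0}$.
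The latter maps finitely to the former, hence onto it.
So we may take $t$ to be fixed by $\sigma_0$.
Then $\wt(I(t))$ is a nonzero multiple of $\sum_{w \in W_J^{\sigma_0}} [wt]$, a contradiction.
\end{proof}

\subsection{The central character after base change}
Let $\MM^e(\tl\Xi) = \HH^e \otimes_\HH \MM(\tl\Xi)$ be the induced virtual twisted module.

\begin{thm}\label{key}
Suppose that the constituents of the stable virtual character $\Xi^*$ are anti-tempered
and have real infinitesimal character $\nu$.
Then every constituent of $\MM^e(\tl\Xi)$ is anti-tempered,
and its real weights are conjugate to $\nu$ under the absolute Weyl group of $G$.
\end{thm}
\begin{proof}
The first statement follows from Lemma \ref{langlands} and \eqref{anti}.
Fix a constituent, and apply Lemma \ref{EM} to the part of $\MM^e(\tl\Xi)$ with its central character.
We obtain a weight $t$ with $c_t \neq 0$.
Write $|t| = q_E^\mu$.
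By \eqref{anti}, we may regard $\mu$ as an element of $V^*$ which vanishes on $V^{W_H}$.
The real weights of our constituent are $W_H$-conjugate to $\mu$,
so it is enough to prove that $\mu$ is conjugate to $\nu$.

We have $\MM^e = \bigoplus_{\lambda \in \Lambda/Q} b_\lambda \otimes \MM$.
So there is $\lambda \in \Lambda$ such that $b_\lambda A_0$ lies in $\HH A$
and has nonzero trace on the part of $\MM(\tl\Xi)$ of real weight $\mu$.
Let $\sigma' \in W_\theta\sigma$ be the element which acts as translation by $\lambda$ composed with $\sigma_0$.
Its linear part preserves $V^+$, and we denote it again by $\sigma_0$.

Choose $v \in V^+ \cap V^{\sigma_0}$ in general position.
Let $P$ be the parabolic subgroup of $G_E$ defined by $v$, with Levi subgroup $M = Z_G(v)$.
Then $\sigma'$ normalizes $P$ and $M$.
Since $v$ is regular for $H^\vee$, no wall of $W_\theta$ belongs to $M^0 = M \cap G^0$.
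A power of $\sigma'$ is a translation in $V^{\sigma_0}$, and these directions are central in $M$.
So, by Lang's theorem for the parahoric subgroup of $T$,
we can lift $\sigma'$ to an element of $\tl{G}$ whose $m$-th power is central in $M$.
Up to conjugation and central translations only finitely many $\sigma'$ occur, so one $m$ works for all of them.

This lift defines an $F$-form $M'$ of $M$, which is an inner form of a Levi subgroup $M^*$ of $G^*$.
The element $\Gamma$ gives a wild datum for $M'$.
The torus $T$ gives an elliptic maximal torus $T'$ of $M'$, and $\theta_E$ descends to it.
We may conjugate $(P,M)$ to a pair $(P^*,M^*)$ defined over $F$ in $G^*$.

Take $v$ to be a large translation coming from $T(E)$.
By (H1), the operator $b_v b_\lambda A_0$ is supported on the double coset of $v\sigma'$,
and this element contracts the unipotent radical of $P$.
Under the Jacquet isomorphism for $P$,
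it therefore becomes a nonzero multiple of the twisted Hecke operator for $M$ supported on $v\sigma'$.
Cancelling $b_v$, we find that the twisted Hecke operator for $M$ supported on $\sigma'$
has nonzero trace on the part of $r_P\tl\Xi$ with central exponent $\mu$.

The type of $M(E)$ which appears here is the restriction of our type for $G(E)$.
The sign characters for $G$ and for $M$ can differ, so that $\theta_E$ gets multiplied by a character $\eta$.
By (Y1), $\eta$ extends to the reductive quotient at a general point of any wall of $M^0$.
So it is trivial on all affine coroots of $M^0$.
Thus $\theta_E\eta$ is still nontrivial on every such coroot.

Now $r_P\tl\Xi$ is the base change of $r_{P^*}\Xi^*$.
Decompose the latter by central characters.
Apply Lemma \ref{shintani} to $M'$ at the point $y'$ attached to $T'$, where the group $W_0$ is trivial.
We conclude that the transfer of $r_{P^*}\Xi^*$ to $M'(F)$ has a constituent $\pi'$ with central exponent $\mu$,
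such that $V_{y'}(\pi')$ meets the Deligne--Lusztig character of $T'$ and the descent of $\theta_E\eta$.
This torus is elliptic, and the character is nontrivial on every affine coroot.
By (Y2), $\pi'$ is a non-singular supercuspidal representation in the sense of \cite{Kal}.
So $\nu(\pi') = \mu$ by (S4).
On the other hand, by (S3) and the compatibility with parabolic induction, $\nu(\pi')$ is conjugate to $\nu$.
\end{proof}

We next recall how anti-tempered modules restrict to finite parabolic subgroups.
Let $\mathbb{H}$ be a complex reductive group with Weyl group $W_{\mathbb{H}}$ and root lattice $Q_{\mathbb{H}}$.
Let $W_0 \subset Q_{\mathbb{H}} \rtimes W_{\mathbb{H}}$ be the stabilizer of a point.
Let $\xi$ be a compact element of the maximal torus which centralizes a nilpotent element $e$.
Let $W_\xi$ be the Weyl group of the connected centralizer of $\xi$,
and $\BB^\xi_e$ the Springer fiber of $e$ for this centralizer.
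Put
\[
N(\xi,e) = \Ind_{Q_{\mathbb{H}} \rtimes W_\xi}^{Q_{\mathbb{H}} \rtimes W_{\mathbb{H}}}
\bigl( \xi \otimes H^*(\BB^\xi_e) \bigr),
\]
where $H^0$ carries the trivial representation.
\begin{description}
\item[(L1)]
If a member of a family $\FF$ of $W_0$ occurs in $N(\xi,e)$, then $e \leq \oo_{\mathbb{H}}(\FF)$.
\item[(L2)]
A simple anti-tempered $\HH^e$-module has central character $\xi q_E^{h/2}$,
where $h$ is the neutral element of an $\mathfrak{sl}_2$-triple $(e,h,f)$ for $H^\vee$ centralized by $\xi$.
Its restriction to $\HH(W_0)$ deforms to a summand of the restriction of $N(\xi,e)$.
\end{description}
Statement (L2) is contained in the Kazhdan--Lusztig classification \cite{KL}.
The multiplicity space in (L1) is the stalk at $\xi\exp(e)$ of a character sheaf in the family $\FF$.
So (L1) is the theorem on unipotent supports \cite[Theorem 10.7]{L3}, in the closure form of \cite{AA}.

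\begin{prop}\label{monodromy}
Let $\delta$ be a discrete series representation of $G(F)$,
and let $\rho$ be a constituent of $V_y(\hat\delta)$ with family $\FF$.
Then there is a nilpotent element $e$ for $H^\vee$ with $e \leq \oo_H(\FF)$
whose neutral element is $G^\vee$-conjugate to $2\nu(\delta)$.
\end{prop}
\begin{proof}
Take $\Theta$ from Lemma \ref{positive}, with $r$ the depth of $\delta$.
Every irreducible representation with some nonzero $V_{y'}$ for our wild datum has depth at most $r$.
Put $\Xi = D(\Theta)$.
By (S1)--(S3), $\Xi$ is the transfer of a stable virtual character $\Xi^*$
which satisfies the hypothesis of Theorem \ref{key} with $\nu = \nu(\delta)$.

An element $\omega \in \Omega^\sigma$ commutes with $\sigma$.
It carries the facet of $C$ containing $y$ to another $\sigma$-stable facet,
in which we choose a $\sigma$-fixed point $y_\omega$.
It carries $\tl\chi_\FF$ to $\tl\chi_{\omega\FF}$.
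The formula for an induced character and Lemma \ref{shintani} give
\[
[\MM^e(\tl\Xi) : \tl\chi_\FF]
= \sum_{\omega \in \Omega^\sigma} [\MM(\tl\Xi) : \tl\chi_{\omega\FF}]
= \frac{\zeta}{c} \sum_{\omega \in \Omega^\sigma} \pair{V_{y_\omega}(\Xi), R_{\omega\FF}}.
\]
Up to one global sign, the part of $\Xi$ of depth at most $r$ is
\[
\sum_{\delta'} \deg(\delta')\, (-1)^{\rk Z(M(\delta'))}\, \hat\delta',
\]
where $M(\delta')$ is the Levi subgroup of the cuspidal support of $\delta'$.
By (Y2) and Lemma \ref{sign},
each constituent of each $V_{y_\omega}(\hat\delta')$ contributes to the sum over $\omega$
either zero or a number of one fixed sign.
The contribution of $\rho$ is not zero.
Hence $[\MM^e(\tl\Xi) : \tl\chi_\FF] \neq 0$, and some constituent of $\MM^e(\tl\Xi)$ contains $\chi_\FF$.
Now apply Theorem \ref{key}, (L2) and (L1) to this constituent.
\end{proof}

\section{Spaltenstein duality}\label{sec.duality}
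In this section we state the remaining combinatorial step, deduce Theorem \ref{main}, and then prove that step.

\subsection{The duality inequality}
Let $\GG$ be a complex reductive group with a pinned automorphism $\tau$ of finite order.
Let $x \in \TT\tau$ and $s \in \TT^\vee\tau$.
Define $\GG_x$ and $H^\vee$ as in Section \ref{sec.families}, and define $W_0$ by \eqref{W0}.
Let $u$ and $e$ be nilpotent orbits for $\GG_x$ and $H^\vee$, respectively.
We say that they are \emph{linked} if there is a family $\FF$ of $W_0$ with
\[
u \leq \oo_x(\FF \otimes \sgn), \qquad e \leq \oo_H(\FF).
\]
This relation is symmetric in the two sides, and persists when $u$ or $e$ is replaced by a smaller orbit.

\begin{prop}\label{SI}
If $u$ and $e$ are linked, then $\Sat u \leq d_{\GG}(\Sat e)$.
\end{prop}

\subsection{Proof of Theorem \ref{main}}
Let $T_1$ be a maximal torus of the quasi-split inner form of $G$.
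The group $G_1 = (G \times T_1)/Z(G)$ has a connected center and the same derived group as $G$.
Every discrete series representation of $G(F)$ occurs in the restriction of one of $G_1(F)$.
Restriction commutes with Zelevinsky--Aubert duality,
and its constituents are conjugate under $G_1(F)$.
So restriction preserves the geometric wavefront set, and it is compatible with $\nu$.
To treat a discrete series representation $\delta$, we may therefore assume that the center of $G$ is connected.

Choose a wild datum for $\hat\delta$ by (Y2).
Applying Proposition \ref{monodromy} to any constituent of a nonzero $V_y(\hat\delta)$ proves part (1).
Now let $\oo \in \bar\NN(\hat\delta)$, and take $y$, $\rho$ and $\FF$ from Proposition \ref{WF}.
Let $e$ be given by Proposition \ref{monodromy}.
Its $G^\vee$-orbit has neutral element $2\nu(\delta)$, so it is $\oo^\vee(\delta)$.
The orbits $u = \oo_x(\FF \otimes \sgn)$ and $e$ are linked.
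Since $\GG^\vee$ is a Levi subgroup of $G^\vee$, Proposition \ref{SI} and \eqref{BV} give
\[
\oo \leq \Ind_{G^0}^G(\Sat u) \leq \Ind_{G^0}^G d_{\GG}(\Sat e) = d_G(\oo^\vee(\delta)).
\]

For general $\pi$, we use the reduction of \cite{CK, HLLS}.
Let $(L,\delta)$ be the pair used to define $\oo^\vee(\pi)$.
Then $\hat\pi$ is a subquotient of a representation induced from an unramified twist of $\hat\delta$.
By \cite{MW}, the coefficients at maximal orbits are positive,
and the maximal orbits of an induced representation are induced orbits.
So every $\oo \in \bar\NN(\hat\pi)$ satisfies
\[
\oo \leq \Ind d_L(\oo^\vee(\delta)) = d_G(\oo^\vee(\pi)).
\]
This proves part (2). \qed

\subsection{Proof of Proposition \ref{SI} for trivial $\tau$}
The statement depends only on the adjoint group, and is compatible with products.
If $\tau$ permutes $n$ simple factors cyclically, it reduces to the statement for one factor with $\tau^n$.
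So we may assume that $\GG$ is simple.
We write $\BB_u$ and $\BB_e$ for the Springer fibers in $\GG_x$ and $H^\vee$.

Recall that $\chi_{\FF \otimes \sgn} = \chi_\FF \otimes \sgn$,
unless $\FF$ involves one of the three exceptional families in types $E_7$ and $E_8$ \cite{L1}.

Assume that $\tau = 1$.
We may take $u = \oo_x(\FF \otimes \sgn)$ and $e = \oo_H(\FF)$.
Let $\FF_1$ be the family of $W_x$ such that $\FF_1 \otimes \sgn$ contains the Springer representation of $u$.
We claim that some $\chi \in \FF$ occurs in $H^*(\BB_e)$
and that some $\chi_1 \in \FF_1$ occurs in $\Ind_{W_0}^{W_x}\chi$.

If $\FF$ is not exceptional, take $\chi = \chi_\FF$,
and let $\chi_1 \otimes \sgn$ be the Springer representation of $u$.
Suppose that $\FF$ is exceptional on a factor of $W_0$.
If this is also a factor of $W_x$, use the special representation on it for both $\chi$ and $\chi_1$.
Otherwise $W_x$ has type $E_8$, the factor has type $E_7$, and $W_0 = W_H$.
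Both members of the exceptional family of $E_7$ are Springer representations for the orbit $A_4 + A_1$.
So we can take $\chi = \chi_{\FF \otimes \sgn} \otimes \sgn$, with $\chi_1$ as in the first case.
This proves the claim.

Let $Q_\GG$ be the root lattice of $\GG^\vee$,
and regard $W_x$ as the stabilizer of a point in $Q_\GG \rtimes W$.
Then $W_0 = W_x \cap (Q \rtimes W_H)$.
The quotient of $W_x \cap (Q_\GG \rtimes W_H)$ by $W_0$ embeds in $Q_\GG/Q$.
So each of its characters comes from an element $\xi$ of finite order in the center of $H^\vee$.
By Mackey's formula, for some such $\xi$ the representation $\chi_1$ occurs in
\[
\Ind_{Q_\GG \rtimes W_H}^{Q_\GG \rtimes W} \bigl( \xi \otimes H^*(\BB_e) \bigr).
\]
By localization at $s$, the character of $\Ind_{W_H}^{W_\xi} H^*(\BB_e)$ is
$w \mapsto \tr(sw \mid H^*(\BB^\xi_e))$.
So all its constituents occur in $H^*(\BB^\xi_e)$.
Hence $\chi_1$ occurs in the module $N(\xi,e)$ for $\GG^\vee$,
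and (L1) gives $\Sat e \leq \oo_{\GG^\vee}(\FF_1)$.

The orbit $\oo_{\GG^\vee}(\FF_1)$ is, by definition, the Sommers dual of the pair $(\GG_x,u)$ \cite{So}.
It is at most $d(\Sat u)$ by \cite[\S2]{Ac}.
Now \eqref{BV} gives the proposition.

\subsection{Proof of Proposition \ref{SI} for nontrivial $\tau$}
We use induction on the rank.
Now $\GG$ has type $A$, $D$ or $E_6$, and there are no exceptional families.
We first note that
\begin{equation}\label{hom}
u \text{ and } e \text{ are linked}
\iff
\Hom_{W_0}\bigl( H^*(\BB_u), H^*(\BB_e) \otimes \sgn \bigr) \neq 0.
\end{equation}
The implication from right to left is (L1) with $\xi = 1$, applied to both $\GG_x$ and $H^\vee$.
For the converse, the Springer representation of an orbit $e'$ with the trivial local system
occurs in $H^*(\BB_e)$ for all $e \leq e'$.
So $\chi_\FF$ occurs in $H^*(\BB_e)$, and likewise $\chi_\FF \otimes \sgn$ occurs in $H^*(\BB_u)$.

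We call $u$ \emph{distinguished} if it is centralized by no nontrivial torus of $\GG_x$.
In particular $\GG_x$ is then semisimple.

\begin{lem}\label{levi}
Proposition \ref{SI} holds if $u$ or $e$ is not distinguished.
\end{lem}
\begin{proof}
By symmetry, assume that $u$ is centralized by a nontrivial subtorus of $\TT^\tau$.
Its centralizer $L$ is a proper $\tau$-stable Levi subgroup of $\GG$.
By the induction theorem for Springer representations,
$H^*(\BB_u)$ is induced from the cohomology of the Springer fiber of $u$ in $L \cap \GG_x$.
We apply Mackey's formula to \eqref{hom}, and replace $L$ by a $W_x$-conjugate if necessary.
Then this cohomology has a common constituent, on $W_0 \cap W_L$, with $\chi' \otimes \sgn$.
Here $\chi'$ is an irreducible representation of $W_H \cap W_L$ occurring in $H^*(\BB_e)$.

Let $e_L$ be the orbit for $H^\vee \cap L^\vee$ attached to $\chi'$ by the Springer correspondence.
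The multiplicity space of $\chi'$ in $H^*(\BB_e)$ is the stalk at $e$
of a sheaf parabolically induced from the closure of $e_L$.
Hence $e \leq \Ind e_L$ for $H^\vee$.
It follows that $\Sat e \leq \Ind_{L^\vee}^{\GG^\vee}(\Sat e_L)$.

The group $W_0 \cap W_L$ is the group \eqref{W0} for $L$.
So $u$ and $e_L$ are linked for $L$, by \eqref{hom}.
The induction hypothesis and \eqref{BV} give
\[
\Sat e \leq \Ind_{L^\vee}^{\GG^\vee} d_L(\Sat^L u) = d_\GG(\Sat u). \qedhere
\]
\end{proof}

Suppose now that $(u,e)$ is a counterexample.
By Lemma \ref{levi}, both orbits are distinguished,
and neither can be replaced by a smaller, non-distinguished orbit for which the inequality still fails.
In each type we shall deduce that $u$ is regular in $\GG_x$.
By symmetry $e$ is then regular in $H^\vee$, and \eqref{hom} forces $W_0 = 1$.
This will give a contradiction.
For the data on nilpotent orbits used below, see \cite{CM}.

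\medskip
\noindent\emph{Types $A_{n-1}$ and $D_n$ with $\tau$ of order $2$.}
Let $\lambda$ and $\mu$ be the partitions of $\Sat u$ and $\Sat e$.
The desired inequality is $\lambda \leq \mu^t$.
Up to isogeny, $\GG_x$ is $\Sp_a \times \SO_b$ in type $A$,
and $\SO_a \times \SO_b$ with $a$ and $b$ odd in type $D$.
The partition $\lambda$ is the union of the partitions for the two factors,
each of which has distinct parts of equal parity.

For some $j$, the sum of the $j$ largest parts of $\lambda$ exceeds the corresponding sum for $\mu^t$.
Mark these $j$ parts.
If one factor has two marked parts, replace both by their average.
If the unmarked parts of one factor have sum at least $2$, replace them by parts equal to $1$.
Either operation gives a smaller, non-distinguished orbit for which the inequality still fails.
So each factor has at most one marked part, and its unmarked parts have sum at most $1$.
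This means that $u$ is regular.

In type $D$, the sign change in any coordinate lies in $W_0$, so $W_0 \neq 1$.
In type $A$, sort the coordinates into four classes,
according to the factor of $\GG_x$ and the factor of $H^\vee$ to which they belong.
Two coordinates in one class give a reflection in $W_0$, so each class has at most one element.

If $n$ is odd, a sign change lies in $W_0$ unless its coordinate is in the class $(\Sp,\Sp)$.
So $n = 3$ and $\lambda = \mu = (2,1)$.
If $n$ is even, a sign change in the class $(\Sp,\Sp)$ lies in $W_0$, so this class is empty.
Since $\SO_2$ is not semisimple, each of the other three classes then has exactly one element.
So $n = 6$ and $\lambda = \mu = (3,2,1)$.
In both cases $\lambda = \mu^t$, a contradiction.

\medskip
In the two remaining types, we call a reflection of $W^\tau$ \emph{long}
if it comes from a $\tau$-fixed root, and \emph{short} otherwise.
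A tilde marks a factor generated by short reflections.
No root is doubled, so $W_0$ contains all the reflections in $W_x \cap W_H$.

\medskip
\noindent\emph{Type $D_4$ with $\tau$ of order $3$.}
The semisimple centralizers are $G_2$, $\tl{A}_2$ and $A_1 \times \tl{A}_1$.
Their regular orbits saturate to $(7,1)$, $(5,3)$ and $(3,3,1,1)$.
The only other distinguished orbit is $G_2(a_1)$, which saturates to $(3,3,1,1)$.
This partition is self-dual, and the duals of the other two are at most $(2,2,1^4)$.

If $u = G_2(a_1)$, then $\Sat e \neq (3,3,1,1)$.
We can then replace $u$ by the smaller orbit $\tl{A}_1$, with saturation $(3,2,2,1)$, and the inequality still fails.
So $u$ is regular, and likewise $e$.
The groups $G_2$ and $\tl{A}_2$ contain all short reflections, and $A_1 \times \tl{A}_1$ contains one.
So $W_0 = 1$ forces both centralizers to be $A_1 \times \tl{A}_1$, and then the inequality holds.

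\medskip
\noindent\emph{Type $E_6$.}
The semisimple centralizers and their distinguished orbits are as follows.
\[
\begin{array}{c|c|c}
\text{centralizer} & \text{orbit} & \text{saturation in } E_6 \\ \hline
F_4 & \text{regular},\ F_4(a_1),\ F_4(a_2) & \geq A_5 \\
F_4 & F_4(a_3) & D_4(a_1) \\
C_4 & \text{regular},\ (6,2) & \geq A_5 \\
B_3 \times \tl{A}_1 & \text{regular} & D_5(a_1) \\
\tl{A}_3 \times A_1 & \text{regular} & A_4 + A_1 \\
\tl{A}_2 \times A_2 & \text{regular} & D_4(a_1)
\end{array}
\]
In the first and third rows, each orbit lies above the regular orbit of a Levi subgroup $C_3$, which saturates to $A_5$.
The fourth and fifth rows come from $\SO_7 \times \SO_3 \subset \SO_{10}$
and $\SO_6 \times \SL_2 \subset \SL_6 \times \SL_2$.
The orbit $D_4(a_1)$ is self-dual, of dimension $58$.
All other saturations in the table are at least $A_4 + A_1$.
Their duals are therefore at most $A_2 + 2A_1$, which has dimension $50$.

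Suppose that $u$ is not regular.
If $\Sat e \neq D_4(a_1)$, replace $u$ by the regular orbit of a Levi subgroup $B_2$.
This is smaller, and saturates to $A_3$, of dimension $52$.
If $\Sat e = D_4(a_1)$, then $u \neq F_4(a_3)$, and we replace $u$ by the regular orbit of $C_3$.
Its saturation $A_5$ has dimension $64$.
In both cases the inequality still fails, which is impossible.
So $u$ and $e$ are regular.

It remains to see that any two of the centralizers share a reflection,
unless both are $\tl{A}_2 \times A_2$, in which case the inequality holds.
The long roots of $F_4$ form a system of type $D_4$, and so do the short roots.
The groups $F_4$ and $C_4$ contain all short reflections, and each centralizer contains at least one.
A subsystem $A_3 \subset D_4$ is the set of roots on which a minuscule coweight is even.
So it meets every subsystem $A_2$, and hence every subsystem $A_3$.
Using long roots, this settles the pairs formed by $B_3 \times \tl{A}_1$ with itself or with $\tl{A}_2 \times A_2$.
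Using short roots, it settles the pairs formed by $\tl{A}_3 \times A_1$ with itself or with $\tl{A}_2 \times A_2$.
Finally, the short roots fall into three orthogonal frames.
The group $B_3 \times \tl{A}_1$ contains one whole frame, and $\tl{A}_3$ meets all three.
So $W_0 \neq 1$ in all these cases.

This completes the proof of Proposition \ref{SI}. \qed

\end{document}
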